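\documentclass{elsarticle}
\usepackage{amssymb,amsmath,amsthm}

\def\BIS{\textsc{\#BIS}}
\def\binTutte{\textsc{Binary}\allowbreak\textsc{Matroid}\allowbreak\textsc{Tutte}}
\def\APred{\leq_\mathrm{AP}}
\def\gf{\mathrm{GF}(2)}
\def\calN{\mathcal{N}}
\def\calW{\mathcal{W}}
\def\one{\mathbf{1}}
\def\tr{^{\mathsf T}}
\def\Ex{\mathbb{E}}
\DeclareMathOperator{\cl}{cl}
\let\epsilon=\varepsilon

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Approximating the Tutte polynomial of a binary matroid: the threshold at $q=1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the approximation of the Tutte polynomial $T(M;x,y)$ at points with $x,y\geq0$ and $\max(x,y)\geq1$. Put $q=(x-1)(y-1)$. Goldberg and Jerrum proved that, for binary matroids, the problem is \BIS-hard when $q\geq2$. We classify all the remaining points of this region: (i)~for $q\leq1$ there is an FPRAS, which works for every matroid given by an independence oracle, and (ii)~for $q>1$ the problem is \BIS-hard for binary matroids. The first statement was known when $x,y\geq1$. On the strip $0\leq y<1\leq x$ and its mirror image it is new even for graphs. It rests on a proof of the conjecture that the down-up walk on the no-broken-circuit bases of a matroid mixes in polynomial time. As a consequence, we obtain an FPRAS for counting the acyclic orientations of a graph, the strongly connected orientations of a graph, and the regions of a hyperplane arrangement.
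\end{abstract}

\begin{keyword}
Tutte polynomial of a binary matroid\sep broken circuit complex\sep rapid mixing\sep acyclic orientations.
\end{keyword}

\maketitle

\section{Introduction}

A matroid $M$ with ground set $E$ and rank function $r_M$ has Tutte polynomial
\[
T(M;x,y)=\sum_{A\subseteq E}(x-1)^{r_M(E)-r_M(A)}(y-1)^{|A|-r_M(A)}.
\]
In the coordinates $q=(x-1)(y-1)$ and $\gamma=y-1$ of statistical physics, and for $q\neq0$, this becomes
\begin{equation}\label{eq:Z}
T(M;x,y)=(x-1)^{r_M(E)}Z(M),\qquad Z(M)=\sum_{A\subseteq E}q^{-r_M(A)}\gamma^{|A|}.
\end{equation}
Exact evaluation is \#P-hard away from the curve $q=1$ and a few special points~\cite{JVW}. One therefore asks where there is a fully polynomial randomised approximation scheme (FPRAS).

Goldberg and Jerrum~\cite[Theorem~1]{GJbinary} treated binary matroids with $q\geq2$. For $\gamma<0$ they showed that, except at three special points, an FPRAS would imply $\mathrm{NP}=\mathrm{RP}$. For $\gamma>0$ they showed that approximation is at least as hard as for \BIS, the problem of counting independent sets in bipartite graphs, which is conjectured to have no FPRAS. Their proof uses the hardness of the graphic case for $q>2$~\cite{GJpotts}, and a representation by spins for $q=2$. Neither argument applies when $1<q<2$. For graphs there is an FPRAS at $q=2$, $\gamma>0$~\cite{JS}.

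The main algorithmic advance since then is due to Anari, Liu, Oveis Gharan and Vinzant~\cite{ALOV}. For any matroid given by an independence oracle, they gave an FPRAS for the number of bases, and for $Z(M)$ when $0<q\leq1$ and $\gamma>0$. This accounts for the points with $x,y\geq1$ and $q\leq1$. For $q>1$ and $\gamma>0$, Liu and Yin~\cite{LY} recently gave an approximation algorithm that runs in time $\exp(\widetilde O(|E|^{1/3}))$.

The strip $0\leq y<1\leq x$ and its mirror image have resisted both algorithms and hardness proofs. They contain the point $(2,0)$, which counts acyclic orientations, and the point $(0,2)$, which counts strongly connected orientations. An FPRAS at $(2,0)$ is known for certain sparse graphs~\cite{Bordewich}, but the general problems are long-standing; see~\cite{BCT,Jerrum,LLO}. Both would be solved by a sampler for the no-broken-circuit (nbc) bases of a matroid. Abdolazimi, Lindberg and Oveis Gharan~\cite{ALO} record the conjecture that the natural down-up walk on these bases mixes rapidly. They also show that the method of~\cite{ALOV} cannot prove it, because approximately counting the nbc bases that contain a prescribed set is NP-hard.

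In Theorem~\ref{thm:mix} we prove this conjecture. We also extend the \BIS-hardness result of~\cite{GJbinary} from $q\geq2$ to $q>1$. Together these results give Theorem~\ref{thm:main}: if \BIS{} has no FPRAS, then at a point with $x,y\geq0$ and $\max(x,y)\geq1$ the Tutte polynomial of a binary matroid has an FPRAS \emph{if and only if} $q\leq1$. Applications are given in Section~\ref{sec:apps}. We do not settle the square $0\leq x,y<1$, nor the case of graphs with $1<q<2$.

\subsection{Matroid preliminaries}

Our terminology is that of Oxley~\cite{Oxley}. We write $\cl(A)$ for the closure of~$A$, and $A+e$ and $A-e$ for $A\cup\{e\}$ and $A\setminus\{e\}$. The \emph{truncation} of $M$ to rank~$k$ has rank function $\min(r_M(A),k)$. The \emph{$\ell$-thickening} of $M$ replaces every element by $\ell$ elements in parallel, and the \emph{$s$-stretch} replaces every element by $s$ elements in series. An independence oracle for $M$ yields one for each of these matroids and for the dual~$M^*$.

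Suppose that $M$ has no loops and that $E$ is linearly ordered. A \emph{broken circuit} is a circuit with its least element removed. A set is \emph{nbc} if it contains no broken circuit. Such a set is independent, and its subsets are nbc.

\subsection{The Tutte polynomial of a binary matroid}

We use the following standard facts~\cite{BO,JVW}, in which $M$ has $n$ elements and rank~$r$, and $[k]_z=1+z+\dots+z^{k-1}$.
\begin{enumerate}
\item[(T1)] $T(M;x,y)$ has non-negative coefficients and total degree at most~$n$. So changing $x,y\geq0$ by factors in $[e^{-\eta},e^\eta]$ changes its value by a factor in $[e^{-\eta n},e^{\eta n}]$. Also $T(M^*;x,y)=T(M;y,x)$.
\item[(T2)] If $M$ has a loop then $T(M;x,0)=0$. Otherwise $T(M;x,0)=\sum_{k=0}^r\omega_k(x-1)^{r-k}$, where $\omega_k$ is the number of nbc sets of size~$k$.
\item[(T3)] The Tutte polynomials of the $\ell$-thickening and the $s$-stretch are, respectively,
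\[
[\ell]_y^{\,r}\;T\Bigl(M;1+\frac{x-1}{[\ell]_y},\,y^\ell\Bigr)
\quad\text{and}\quad
[s]_x^{\,n-r}\;T\Bigl(M;x^s,\,1+\frac{y-1}{[s]_x}\Bigr).
\]
\end{enumerate}
A matroid is \emph{binary} if it is given by linear dependence among the columns of a matrix over~$\gf$. Each fixed pair $(x,y)$ defines a computational problem.
\begin{description}
\item[Problem] $\binTutte(x,y)$.
\item[Instance] A matrix over $\gf$, whose columns define a matroid~$M$.
\item[Output] $T(M;x,y)$.
\end{description}
When $q\neq0$ this is equivalent, by~(\ref{eq:Z}), to the problem that is indexed by $(q,\gamma)$ in~\cite{GJbinary}.

\subsection{Standard definitions: approximation schemes and reductions}

An FPRAS for a non-negative function $F$ takes an instance and a tolerance $\epsilon\in(0,1)$. It runs in time polynomial in the instance size and $1/\epsilon$, and with probability at least $3/4$ it returns the value of $F$ to within a factor $e^{\pm\epsilon}$. Taking medians reduces the failure probability, and we do this without comment. A real number is \emph{efficiently approximable} if it can be estimated in this sense. We write $F\APred G$ if there is an FPRAS for $F$ that may call an approximation scheme for~$G$ with inverse-polynomial tolerances~\cite{DGGJ}. The problem $G$ is \emph{\BIS-hard} if $\BIS\APred G$.

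\section{Approximating the Tutte polynomial of a binary matroid}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $x,y\geq0$ be efficiently approximable, with $\max(x,y)\geq1$, and let $q=(x-1)(y-1)$.
\begin{enumerate}
\item\label{item:easy} If $q\leq1$ then $\binTutte(x,y)$ has an FPRAS. Indeed, there is an FPRAS for $T(M;x,y)$ for arbitrary matroids $M$ given by an independence oracle.
\item\label{item:hard} If $q>1$ then $\BIS\APred\binTutte(x,y)$.
\end{enumerate}
\end{theorem}

The new cases are $\min(x,y)<1$ in Item~(\ref{item:easy}) and $1<q<2$ in Item~(\ref{item:hard}). The proof consists of
\begin{enumerate}
\item an identity that reduces the analysis of the down-up walk to one inequality for each nbc set of corank two (Lemma~\ref{lem:bochner}),
\item a proof of that inequality (Lemma~\ref{lem:link}), which gives rapid mixing (Theorem~\ref{thm:mix}),
\item the passage from sampling nbc bases to evaluating $T$ on the strip (Lemmas~\ref{lem:count} and~\ref{lem:strip}), and
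\item an encoding of \BIS{} by weighted subspaces, which are then implemented by random vectors (Lemmas~\ref{lem:subspaces}--\ref{lem:hard}).
\end{enumerate}

In Sections~\ref{sec:nbc}--\ref{sec:mix}, $M$ is a loopless matroid of rank $r\geq1$ on $E=\{1,\dots,n\}$, with the natural order. We write $I_{\geq t}=\{e\in I: e\geq t\}$, and $\calN_k$ for the family of nbc sets of size~$k$. The all-ones vector and matrix are $\one$ and~$J$.

\subsection{Broken circuits}\label{sec:nbc}

The first lemma is well known~\cite{Bjorner}.

\begin{lemma}\label{lem:nbc}
\begin{enumerate}
\item[(i)] An independent set $I$ is nbc if and only if $\cl(I_{\geq t})\subseteq E_{\geq t}$ for all $t\in E$.
\item[(ii)] If $I$ is nbc and not spanning, then $I+\min(E\setminus\cl(I))$ is nbc.
\item[(iii)] Any two nbc bases are joined by a sequence of nbc bases in which consecutive members differ by one exchange.
\end{enumerate}
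\end{lemma}

\begin{proof}
(i) A broken circuit $C-c\subseteq I$ gives $c\in\cl(I_{\geq c+1})$. Conversely, if $c\in\cl(I_{\geq t})$ and $c<t$, then $I_{\geq t}+c$ contains a circuit with least element~$c$.

(ii) Let $e=\min(E\setminus\cl(I))$. A broken circuit $C-c\subseteq I+e$ must contain~$e$. Then $c<e$, so $c\in\cl(I)$. Hence $e\in\cl(C-e)\subseteq\cl(I)$, a contradiction.

(iii) While possible, replace some $b\in B$ by a smaller element $\min(E\setminus\cl(B-b))$. By~(ii), $B$ remains nbc. The process stops when no exchange reduces the sum of~$B$, that is, at the unique basis of least sum.
\end{proof}

For an nbc set $I$, let $X(I)=\{a\notin I: I+a\text{ is nbc}\}$. For $a,a'\in X(I)$, define
\[
m_I(a,a')=\begin{cases}
a,&\text{if $a=a'$,}\\
0,&\text{if $a\neq a'$ and $I+a+a'$ is independent,}\\
\min C,&\text{if $I+a+a'$ contains a (necessarily unique) circuit $C$.}
\end{cases}
\]
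For an integer $t\geq0$, let $H^I_t$ be the symmetric matrix indexed by $X(I)$ with entries $\max(m_I(a,a')-t,\,0)$.

\begin{lemma}\label{lem:m}
If $a\neq a'$ then $m_I(a,a')\in I\cup\{0\}$ and $m_I(a,a')<\min(a,a')$. For all $a,a'\in X(I)$ and $t\in E$,
\begin{equation}\label{eq:m}
m_I(a,a')\geq t\quad\Longleftrightarrow\quad a\geq t\ \text{ and }\ a'\in\cl(I_{\geq t}+a).
\end{equation}
The $0/1$ matrix $P^I_t$ of this relation is positive semidefinite. Finally, for every $t\geq0$ and every vector~$\xi$,
\begin{equation}\label{eq:psd}
\xi\tr H^I_t\xi\geq\sum_{a\in X(I):\,a>t}\xi_a^2.
\end{equation}
\end{lemma}

\begin{proof}
The circuit $C$ contains both $a$ and $a'$. Its least element is not~$a$, since $I+a'$ contains no broken circuit, and likewise it is not~$a'$. This proves the first claim. For $a\neq a'$, we have $a'\in\cl(I_{\geq t}+a)$ exactly when $C$ exists and $C-a-a'\subseteq I_{\geq t}$. This says that $m_I(a,a')\geq t$, and it implies $a>t$. The case $a=a'$ of~(\ref{eq:m}) is trivial.

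The relation (\ref{eq:m}) is an equivalence relation on $X(I)_{\geq t}$, namely being parallel in $M/I_{\geq t}$. So $\xi\tr P^I_t\xi$ is a sum of squares, one for each class. If $t\in X(I)$ then $\{t\}$ is a class, by the first claim. Now (\ref{eq:psd}) follows from $H^I_t=\sum_{u>t}P^I_u$.
\end{proof}

We shall twice use the following observation. If a symmetric matrix $H$ is positive definite on the vectors with sum zero, then every vector has a unique expression
\begin{equation}\label{eq:decomp}
c\one+H\xi\qquad\text{with }c\in\mathbb{R}\text{ and }\one\tr\xi=0.
\end{equation}
Indeed, $c\one+H\xi=0$ implies $\xi\tr H\xi=0$, so the linear map $(c,\xi)\mapsto c\one+H\xi$ is injective, and the dimensions agree.

\subsection{An operator on nbc bases}

We study an auxiliary operator $L$ by Bochner's method, that is, by comparing $L^2$ with~$L$. This method has been used for Markov chains~\cite{BCDP} and for mixed volumes~\cite{SvH}, and reductions to faces of codimension two are familiar from~\cite{Oppenheim}. Our choice of $L$ was suggested by reading the Hodge--Riemann relations for matroids~\cite{AHK} as a Brascamp--Lieb inequality~\cite{BL}. None of these results is used in the proof.

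Put $\tau_e=rn+e$ and $w(I)=\prod_{e\in I}\tau_e^{-1}$. For real functions $f$ and $h$ on $\calN_r$, let $\langle h,f\rangle=\sum_Bw(B)h(B)f(B)$.

Let $f:\calN_r\to\mathbb{R}$ and $R\in\calN_{r-1}$. The set $X(R)$ is non-empty by Lemma~\ref{lem:nbc}(ii). By (\ref{eq:psd}) and~(\ref{eq:decomp}), there are a unique scalar $c_R$ and a unique vector $i_R$ indexed by $X(R)$ such that
\begin{equation}\label{eq:current}
f(R+b)=c_R+\sum_{b'\in X(R)}m_R(b,b')\,i_R(b')\quad(b\in X(R)),\qquad \one\tr i_R=0.
\end{equation}
One may picture a tree of resistors with a leaf at height $b$ for each $b\in X(R)$, in which the branches to $b$ and $b'$ separate at height $m_R(b,b')$. Then $i_R$ lists the currents at the leaves when these are held at potentials $f(R+b)$. Define
\[
(Lf)(B)=\sum_{b\in B}\tau_b\,i_{B-b}(b).
\]

For $S\in\calN_{r-2}$, call $a,b\in X(S)$ \emph{adjacent} if $S+a+b\in\calN_r$. Define
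\begin{equation}\label{eq:Q}
Q_S(f)=\sum_{(a,b)\text{ adjacent}}i_{S+a}(b)\,i_{S+b}(a)
\;-\sum_{a\in X(S)}\ \sum_{\substack{b,b'\in X(S+a)\\ m_{S+a}(b,b')=a}}i_{S+a}(b)\,i_{S+a}(b').
\end{equation}
All sums over pairs are over ordered pairs.

\begin{lemma}\label{lem:bochner}
The operator $L$ is self-adjoint and positive semidefinite, and its kernel consists of the constant functions. Moreover,
\begin{align}
\langle f,Lf\rangle&=\sum_{R\in\calN_{r-1}}w(R)\;i_R\tr H^R_0\,i_R,\label{eq:energy}\\
\langle Lf,Lf\rangle-\langle f,Lf\rangle&=\sum_{S\in\calN_{r-2}}w(S)\,Q_S(f).\label{eq:bochner}
\end{align}
\end{lemma}

\begin{proof}
Let $i'_R$ be the vector that (\ref{eq:current}) associates with a second function~$h$. Since $w(R+b)\tau_b=w(R)$,
\[
\langle h,Lf\rangle=\sum_Rw(R)\sum_{b\in X(R)}h(R+b)\,i_R(b)=\sum_Rw(R)\,(i'_R)\tr H_0^R\,i_R.
\]
This gives self-adjointness, semidefiniteness and~(\ref{eq:energy}). By~(\ref{eq:psd}), $Lf=0$ if and only if every $i_R$ vanishes. By Lemma~\ref{lem:nbc}(iii), this happens if and only if $f$ is constant.

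Expanding the square gives
\[
\langle Lf,Lf\rangle=\sum_Rw(R)\sum_b\tau_b\,i_R(b)^2+\sum_Sw(S)\sum_{(a,b)\text{ adjacent}}i_{S+a}(b)\,i_{S+b}(a).
\]
As $\one\tr i_R=0$, we may add $rn$ to every entry of $H^R_0$ in~(\ref{eq:energy}). For $b\neq b'$ the set $R+b+b'$ is dependent, so $m_R(b,b')\in R$. Thus
\[
\langle f,Lf\rangle=\sum_Rw(R)\sum_b\tau_b\,i_R(b)^2+\sum_Rw(R)\sum_{b\neq b'}\tau_{m_R(b,b')}\,i_R(b)\,i_R(b').
\]
In the last sum put $a=m_R(b,b')$ and $S=R-a$, so that $w(R)\tau_a=w(S)$. Subtracting gives~(\ref{eq:bochner}).
\end{proof}

\subsection{The inequality in corank two}

The next lemma is the heart of the algorithm. We arrange certain flats in a tree and attach a number $\Psi$ to each node. This number is non-negative at the root, its total can only grow on passing from a node to its children, and its total over the terminal nodes is $Q_S(f)$.

\begin{lemma}\label{lem:link}
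$Q_S(f)\geq0$ for every $S\in\calN_{r-2}$ and every $f:\calN_r\to\mathbb{R}$.
\end{lemma}

\begin{proof}
Abbreviate $V=X(S)$, $\mu=m_S$, $H_t=H^S_t$, $i_a=i_{S+a}$ and $c_a=c_{S+a}$. For $a,a'\in V$, let $K(a,a')=1$ if $S+a+a'$ is a basis of~$M$, and let $K(a,a')=0$ otherwise. So $K(a,a')=1$ exactly when $\mu(a,a')=0$. Adjacent elements have $K=1$, but the converse may fail.

\medskip\noindent\emph{Step 1: the tree.}
A \emph{node} is a pair $(t,\Lambda)$, where $t\in E$ and $\Lambda=\cl(S_{\geq t}+a+a')$ for some $a,a'\in V$ with $K(a,a')=1$, subject to the condition that
\[
\Lambda_u:=\cl(S_{\geq u}\cup\Lambda)\ \subseteq\ E_{\geq u}\qquad\text{for }1\leq u\leq t.
\]
Note that $\Lambda=\Lambda_t\subseteq\Lambda_{t-1}\subseteq\dots\subseteq\Lambda_1=E$, and that each $(u,\Lambda_u)$ is a node. For $t>1$, the \emph{parent} of $(t,\Lambda)$ is $(t-1,\Lambda_{t-1})$. By Lemma~\ref{lem:nbc}(i), if $a,b\geq t$ are adjacent then $(t,\cl(S_{\geq t}+a+b))$ is a node. An adjacent pair exists by Lemma~\ref{lem:nbc}(ii), so the nodes form a tree with root $(1,E)$. Call a node \emph{terminal} if $t\in\Lambda\setminus S$. We need three facts about a node $(t,\Lambda)$.

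\smallskip
(a) \emph{For $a,a'\in V\cap\Lambda$, the conditions $K(a,a')=1$, $\mu(a,a')<t$ and $\cl(S_{\geq t}+a+a')=\Lambda$ are equivalent.}

The first condition gives $\mu(a,a')=0$, and hence the second. Since $a\geq t$, the second condition and (\ref{eq:m}) show that $S_{\geq t}+a+a'$ is independent and has size $|S_{\geq t}|+2$, which is the rank of~$\Lambda$. This gives the third. The third implies the first because $S\cup\Lambda$ is spanning.

\smallskip
(b) \emph{If the node is not terminal, then each pair $a,a'\in V\cap\Lambda$ with $K(a,a')=1$ lies in the flat of exactly one child.}

Here $t\notin V\cap\Lambda$, so $t<a\leq n$. By~(a), the only candidate is $\Lambda'=\cl(S_{\geq t+1}+a+a')$, and $\Lambda'_u=\Lambda_u$ for $u\leq t$. It remains to see that $t\notin\Lambda'$. This is clear if $t\notin\Lambda$. If $t\in S$, it follows from the independence of $S+a+a'$.

\smallskip
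(c) \emph{If the node is terminal, then it has no children, $t\in V$, and the adjacent pairs in $V\cap\Lambda$ are exactly the pairs $\{t,a\}$ with $a\in A:=(V\cap\Lambda)-t$.}

As $t\notin S$, a child would have the same flat~$\Lambda$, which is not contained in $E_{\geq t+1}$. Now let $a\in A$, and note that $A$ is non-empty. We have $a>t$, so Lemma~\ref{lem:nbc}(i), applied to $S+a$ at $t+1$, gives $t\notin\cl(S_{\geq t}+a)$. Hence $S_{\geq t}+a+t$ spans~$\Lambda$, and $B=S+a+t$ is a basis. For $u\leq t$ we have $\cl(B_{\geq u})=\Lambda_u\subseteq E_{\geq u}$, and for $u>t$ we have $B_{\geq u}=(S+a)_{\geq u}$. So $B$ is nbc, which shows that $t\in V$ and that $t$ is adjacent to~$a$. Finally, if $a,a'\in A$ were adjacent, then by~(a) the closure of $(S+a+a')_{\geq t+1}$ would contain~$t$, contrary to Lemma~\ref{lem:nbc}(i).

\medskip\noindent\emph{Step 2: currents and potentials.}
At a node $(t,\Lambda)$, all vectors are indexed by $V\cap\Lambda$, and $H_t$, $K$ and $J$ are restricted to this set. Define vectors $j$ and $\varphi$ by
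\[
j_a(t,\Lambda)=\sum_{b\in X(S+a)\cap\Lambda}i_a(b),\qquad
\varphi_a(t,\Lambda)=c_a+\sum_{u=1}^tj_a(u,\Lambda_u).
\]
At the root, $j=0$ by~(\ref{eq:current}). At a non-terminal node, (b) shows that $j_a$ is the sum of the values of $j_a$ at the children whose flats contain~$a$.

Suppose that $a,b\in V\cap\Lambda$ are adjacent and $u\leq t$. By~(a), $(S+a)_{\geq u}+b$ spans~$\Lambda_u$. So, by~(\ref{eq:m}), $m_{S+a}(b,b')\geq u$ if and only if $b'\in\Lambda_u$. Summing over $u\leq t$ in~(\ref{eq:current}), we obtain
\begin{equation}\label{eq:star}
f(S+a+b)=\varphi_a(t,\Lambda)+\sum_{b'\in X(S+a)}H^{S+a}_t(b,b')\,i_a(b').
\end{equation}

\medskip\noindent\emph{Step 3: the quantity $\Psi$.}
Starting at the root, we choose at each node a scalar $g$ and a vector $\xi$ with
\begin{equation}\label{eq:inv}
\varphi=g\one+H_t\xi,
\end{equation}
and we set
\[
\Psi=2j\tr\xi-\xi\tr K\xi.
\]
At most one element of $V\cap\Lambda$ fails to exceed~$t$. So, by~(\ref{eq:psd}), $H_t$ is positive definite on the vectors with sum zero, and $H_t+J$ is positive definite.

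At the root, use (\ref{eq:decomp}) to satisfy (\ref{eq:inv}) with $\one\tr\xi=0$. Then
\[
\Psi=\xi\tr(J-K)\xi=\xi\tr P^S_1\xi\geq0.
\]

Now let $(t,\Lambda)$ be a node whose parent has been given the values $g^-$ and~$\xi^-$. Let $\xi^0$ be the restriction of $\xi^-$ to $V\cap\Lambda$. By~(\ref{eq:m}), $H_{t-1}(a,a')=0$ when $a\in\Lambda$ and $a'\notin\Lambda$. Hence the parent's equation~(\ref{eq:inv}) gives, at $(t,\Lambda)$,
\[
\varphi=g^-\one+H_{t-1}\xi^0+j.
\]
Define $\xi$ by $(H_t+J)\xi=\varphi-g^-\one$, and put $g=g^-+\one\tr\xi$. Then (\ref{eq:inv}) holds. By~(a), $H_t+J=H_{t-1}+K$ on $V\cap\Lambda$. So $\Delta=\xi-\xi^0$ satisfies $H_{t-1}\Delta=j-K\xi$, and
\begin{align*}
\Psi-\bigl(2j\tr\xi^0-(\xi^0)\tr K\xi^0\bigr)
&=2\Delta\tr(j-K\xi)+\Delta\tr K\Delta\\
&=\Delta\tr(2H_{t-1}+K)\Delta\\
&=\Delta\tr(H_{t-1}+H_t+J)\Delta\ \geq\ 0.
\end{align*}
Sum the bracket on the left over the children of a non-terminal node. By~(b) and the additivity of~$j$, the result is exactly the value of $\Psi$ at that node. It follows that
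\begin{equation}\label{eq:total}
\sum_{\text{terminal nodes}}\Psi\ \geq\ \Psi(1,E)\ \geq\ 0.
\end{equation}

\medskip\noindent\emph{Step 4: terminal nodes.}
Let $(t,\Lambda)$ be terminal, and let $A$ be as in~(c). For $a\in A$ we evaluate $f(S+a+t)$ by (\ref{eq:star}) in two ways. Since $m_{S+a}(t,b')\leq t$ for all~$b'$, the first way gives $f(S+a+t)=\varphi_a$. For the second, note that $(S+t)_{\geq u}=S_{\geq u}$ when $u>t$. So, by~(\ref{eq:m}), $H^{S+t}_t(a,a')=H_t(a,a')$ for $a'\in X(S+t)$, and this entry vanishes unless $a'\in\Lambda$. Therefore
\[
\varphi_a=\varphi_t+\sum_{a'\in A}H_t(a,a')\,i_t(a')\qquad(a\in A).
\]
Compare this with~(\ref{eq:inv}). Row and column $t$ of $H_t$ vanish, so $g=\varphi_t$. Since $H_t$ is positive definite on~$A$, we get $\xi_a=i_t(a)$ for all $a\in A$.

By~(c), each $a\in A$ has $j_a=i_a(t)$ and $K(t,a)=1$, while $j_t=\sum_{a\in A}\xi_a$. So the terms of $\Psi$ that involve $\xi_t$ cancel, leaving
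\begin{equation}\label{eq:leaf}
\Psi=2\sum_{a\in A}i_a(t)\,i_t(a)-\sum_{a,a'\in A}K(a,a')\,i_t(a)\,i_t(a').
\end{equation}

An adjacent pair $\{t,a\}$ with $t<a$ appears in (\ref{eq:leaf}) at exactly one terminal node, namely $(t,\cl(S_{\geq t}+t+a))$. So the first sums in (\ref{eq:leaf}) add up to the first sum in~(\ref{eq:Q}).

Now let $t\in V$ and $a,a'\in X(S+t)$. By~(\ref{eq:m}), $m_{S+t}(a,a')\geq t$ if and only if $a>t$ and $a'$ lies in the flat of that same terminal node. In this case $m_{S+t}(a,a')>t$ if and only if $\mu(a,a')>t$. By Lemma~\ref{lem:m}, $\mu(a,a')\neq t$, so by~(a) the last condition says that $K(a,a')=0$. Hence the second sums in (\ref{eq:leaf}) add up to the second sum in~(\ref{eq:Q}). The left side of (\ref{eq:total}) is therefore $Q_S(f)$.
\end{proof}

\subsection{Rapid mixing of the down-up walk}\label{sec:mix}

One step of the \emph{down-up walk} on $\calN_r$ deletes a uniformly random element of the current basis, leaving a set~$R$, and then adds a uniformly random element of $X(R)$. Its transition matrix is symmetric and positive semidefinite. By Lemma~\ref{lem:nbc}(i), a step can be simulated in polynomial time with an independence oracle.

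\begin{theorem}\label{thm:mix}
For every loopless matroid of rank $r\geq1$ on $n$ elements, and every order on its ground set, the down-up walk on nbc bases has spectral gap at least $1/(3r^2n)$. From any start, it is within total variation distance $\epsilon$ of uniform after $O\bigl(r^2n(r\log n+\log(1/\epsilon))\bigr)$ steps.
\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:bochner} and~\ref{lem:link}, every eigenvalue $\lambda$ of $L$ satisfies $\lambda^2\geq\lambda\geq0$. So every non-zero eigenvalue is at least~$1$. The kernel of $L$ consists of the constants, so for every~$f$,
\begin{equation}\label{eq:poincare}
\min_c\sum_Bw(B)(f(B)-c)^2\leq\langle f,Lf\rangle.
\end{equation}
Let $d_R$ be the vector $(f(R+b))_{b\in X(R)}$ with its mean subtracted. By (\ref{eq:current}) and~(\ref{eq:psd}),
\[
\|i_R\|^2\leq i_R\tr H^R_0i_R=d_R\tr i_R\leq\|d_R\|\,\|i_R\|.
\]
Hence $\|i_R\|\leq\|d_R\|$ and $i_R\tr H^R_0i_R\leq\|d_R\|^2$. Next, $w(R)\leq(rn)^{1-r}$ and $w(B)\geq(rn)^{-r}(1+1/r)^{-r}\geq(rn)^{-r}/3$. So (\ref{eq:energy}) and (\ref{eq:poincare}) give
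\[
\min_c\sum_B(f(B)-c)^2\leq3rn\sum_R\|d_R\|^2.
\]
If $P$ is the transition matrix of the walk, then $f\tr(f-Pf)=\frac1r\sum_R\|d_R\|^2$. This proves the bound on the gap. The mixing time follows from the standard spectral estimate~\cite[Chapter~12]{LP}, as $|\calN_r|\leq n^r$.
\end{proof}

\subsection{From sampling to the Tutte polynomial}

\begin{lemma}\label{lem:count}
There is an FPRAS for $\omega_k$, where the input is an integer~$k$ and a loopless matroid given by an independence oracle. Hence there is an FPRAS for $T(M;z,0)$, where the input is a matroid $M$ and a rational $z\geq1$.
\end{lemma}

\begin{proof}
We first count nbc bases. Write $\nu(M)$ for their number, and let $M_t$ be the restriction of $M$ to $\{1,\dots,t\}$, so that $\nu(M_0)=1$. The nbc sets of $M_t$ are the nbc sets of $M$ that lie in $\{1,\dots,t\}$.

If $t$ is a coloop of $M_t$ then $\nu(M_t)=\nu(M_{t-1})$. Otherwise $\nu(M_{t-1})/\nu(M_t)$ is the probability that a uniform nbc basis of $M_t$ avoids~$t$. In this case Lemma~\ref{lem:nbc}(ii), applied in $M_t$ to $B-t$, maps each nbc basis $B\ni t$ to an nbc basis avoiding~$t$. The map is at most $n$-to-one, so the probability is at least $1/(n+1)$. By Theorem~\ref{thm:mix}, we can estimate each such ratio to within a factor $e^{\pm\epsilon/n}$ from polynomially many samples; a starting basis is supplied by Lemma~\ref{lem:nbc}(ii). Multiplying the estimates, as in~\cite{JVV}, gives an FPRAS for $\nu(M)$.

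Let $\nu_k$ be the number of nbc sets of size $k$ that contain the element~$1$. For $1\leq k\leq r$, Lemma~\ref{lem:nbc}(i) shows that these are exactly the nbc bases of the truncation to rank~$k$. For other~$k$ we have $\nu_k=0$. If $I$ is nbc and $1\notin I$, then $1\notin\cl(I)$, and so $I+1$ is nbc. Thus $\omega_k=\nu_k+\nu_{k+1}$ for $r\geq1$, and the case $r=0$ is trivial. The last assertion follows from (T2), in which every term is non-negative when $z\geq1$.
\end{proof}

We reach the rest of the strip by the usual device of thickening and stretching~\cite{JVW}.

\begin{lemma}\label{lem:strip}
Let $x\geq1$ and $0\leq y<1$ be efficiently approximable. There is an FPRAS for $T(M;x,y)$ for matroids given by an independence oracle.
\end{lemma}

\begin{proof}
Let $D=\lceil\lambda n/\epsilon\rceil$, where $\lambda$ is a large constant. Here and in the $O$-notation, constants depend on $x$ and~$y$. Compute a rational $\hat x\geq1$ within $1/D$ of~$x$. If $y=0$, apply Lemma~\ref{lem:count} with $z=\hat x$ and use~(T1).

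Otherwise, compute a rational $\hat y\in(0,1)$ within $1/D$ of~$y$, and put $z=1+(\hat x-1)(1-\hat y)\geq1$. Let $s$ be least such that $[s]_z\geq D$. Then $s\leq D$ and $[s]_z\leq1+zD$. Put $y_1=1-1/[s]_z$, and let $\ell$ be least such that $y_1^\ell\leq\hat y$. Then $\ell=O(D)$, and $y'=y_1^\ell$ lies between $(1-1/D)\hat y$ and~$\hat y$.

Let $M'$ be the $s$-stretch of the $\ell$-thickening of~$M$. By~(T3),
\[
T(M';z,0)=[s]_z^{\,\ell n-r}\,[\ell]_{y_1}^{\,r}\;T(M;x',y'),\qquad\text{where } x'=1+\frac{z-1}{1-y'}.
\]
Now $x'=x+O(1/D)$ and $y'=y+O(1/D)$. By (T1), $T(M;x',y')$ is within a factor $e^{\pm\epsilon/2}$ of $T(M;x,y)$ if $\lambda$ is large enough. The matroid $M'$ has polynomial size, so we can estimate $T(M';z,0)$ by Lemma~\ref{lem:count}.
\end{proof}

\subsection{Weighted subspaces}

We turn to hardness. In this subsection and the next, $q>1$ and $\gamma>0$ are fixed and efficiently approximable, and constants may depend on them.

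Let $\calW$ be a list of subspaces $W_1,\dots,W_m$ of a vector space over~$\gf$, with positive weights $\Gamma_1,\dots,\Gamma_m$. Define
\[
Z(\calW)=\sum_{I\subseteq\{1,\dots,m\}}q^{-\dim\sum_{i\in I}W_i}\prod_{i\in I}\Gamma_i.
\]
The quantity $Z(M)$ of (\ref{eq:Z}) is the case in which each subspace is spanned by one column and has weight~$\gamma$. Observe that $\ell$ copies of a subspace, each of weight~$\Gamma$, have the same effect as one copy of weight $(1+\Gamma)^\ell-1$.

Fix an integer $d$ with $q^d>2$. The next lemma is a variant of the reduction from \BIS{} to the hypergraph Tutte polynomial in~\cite{GJpotts}.

\begin{lemma}\label{lem:subspaces}
Given a bipartite graph $G$ with parts $V_1$ and $V_2$, one can construct in polynomial time a list $\calW$ of $|V_1|+|V_2|$ subspaces of $\gf^{d|V_2|}$, with weights in $\{1,q^d-2\}$, such that $Z(\calW)$ is $(1-q^{-d})^{|V_2|}$ times the number of independent sets of~$G$.
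\end{lemma}

\begin{proof}
For each $v\in V_2$, let $W_v$ be a separate block of $d$ coordinates, with weight $q^d-2$. For each $u\in V_1$, let $W_u$ be the sum of the spaces $W_v$ over the neighbours $v$ of~$u$, with weight~$1$. Fix $I\cap V_1$. The sum over $I\cap V_2$ factorises. A vertex $v$ with a neighbour in $I\cap V_1$ contributes $q^{-d}(1+q^d-2)=1-q^{-d}$. Any other vertex $v$ contributes $1+(q^d-2)q^{-d}=2(1-q^{-d})$. The resulting power of~$2$ counts the independent sets of $G$ that meet $V_1$ in $I\cap V_1$.
\end{proof}

\subsection{Implementing a weighted subspace}

We simulate a weighted subspace by many columns of weight~$\gamma$. Random vectors from a subspace are used in~\cite{GJbinary}, and a gadget with two competing phases is used in~\cite{GJpotts}. Here we pad the random vectors with many private coordinates, which produces two phases for every $q>1$. In one phase the chosen columns have no effect on the rest of the matroid, and in the other they span the whole subspace.

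Define
\[
p_-=\frac\gamma{q+\gamma},\qquad p_+=\frac\gamma{1+\gamma},\qquad
\kappa=\log_q\frac{1+\gamma}{1+\gamma/q}.
\]
Then $\kappa$ is the average of the increasing function $e^s/(1+e^s)$ over the interval $\ln(\gamma/q)\leq s\leq\ln\gamma$. Hence $p_-<\kappa<p_+$. Let $\theta=\frac13\min(\kappa-p_-,\,p_+-\kappa)$.

\begin{lemma}\label{lem:gadget}
There is a constant $c>0$ such that the following holds for all sufficiently large~$N$. Let $W$ be a subspace of a vector space $F$ over $\gf$, and let $k$ be an integer with $\kappa N\leq k\leq(\kappa+\theta)N-\dim W$. Put $\alpha=(1+\gamma/q)^N$ and $\Gamma_0=q^{\kappa N-k}$. Choose $N$ vectors independently and uniformly from $W\oplus\gf^k$, and let $W_A$ be the span of those indexed by~$A$. Then, with probability at least $1-e^{-cN}$, every subspace $U$ of $F$ satisfies
\[
\Bigl|\sum_{A\subseteq\{1,\dots,N\}}\gamma^{|A|}q^{\dim U-\dim(U+W_A)}
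-\alpha\bigl(1+\Gamma_0\,q^{\dim U-\dim(U+W)}\bigr)\Bigr|\leq\alpha e^{-cN}.
\]
\end{lemma}

\begin{proof}
Let $z_A$ denote the summand, and put $h=\dim(U+W)-\dim U$. Let $u_A=(\gamma/q)^{|A|}$ and $v_A=\gamma^{|A|}q^{-k}$. Then $\sum_Au_A=\alpha$ and $\sum_Av_A=\alpha\Gamma_0\leq\alpha$. So it suffices to bound $\sum_A|z_A-u_A-q^{-h}v_A|$.

Call $A$ \emph{small} if $|A|\leq(\kappa-\theta)N$, and \emph{large} if $|A|\geq(\kappa+2\theta)N$. Under the normalised weights $u$ and~$v$, the size $|A|$ is binomial with success probability $p_-$ and $p_+$, respectively. By Hoeffding's inequality,
\begin{equation}\label{eq:tails}
\sum_{A\text{ not small}}u_A\leq\alpha e^{-2\theta^2N},\qquad
\sum_{A\text{ not large}}v_A\leq\alpha e^{-2\theta^2N}.
\end{equation}

Let $\rho(A)$ be the dimension of the projection of $W_A$ to $\gf^k$, and put $\delta(A)=\min(|A|,k)-\rho(A)$. Call $A$ \emph{good} if it is small and $\rho(A)=|A|$, or if it is large and $W_A=W\oplus\gf^k$. Call $A$ \emph{bad} otherwise. By a union bound over linear dependencies or over hyperplanes, a given small or large set is bad with probability at most $2^{-\theta N}$.

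If $A$ is small and good then $z_A=u_A$. If $A$ is large and good then $z_A=q^{-h}v_A$. For every~$A$, both $z_A$ and $u_A+q^{-h}v_A$ lie between $0$ and $(u_A+v_A)q^{\delta(A)}$, since $z_A\leq\gamma^{|A|}q^{-\rho(A)}$. So the total error is at most
\[
Y=\sum_{A\text{ small}}v_A+\sum_{A\text{ large}}u_A+\sum_{A\text{ bad}}(u_A+v_A)\,q^{\delta(A)},
\]
which does not depend on~$U$.

Consider a uniformly random $s\times s'$ binary matrix with $s\leq s'$. The space $\gf^s$ has fewer than $4\cdot2^{t(s-t)}$ subspaces of dimension~$t$, and each lies in the left kernel with probability $2^{-ts'}$. Hence $\Pr(\delta(A)\geq t)\leq4\cdot2^{-t^2}$, and
\[
\Ex\,q^{2\delta(A)}\leq C^2:=4\sum_{t\geq0}q^{2t}2^{-t^2}<\infty.
\]
By Cauchy--Schwarz, the expected contribution of $A$ to the last sum in $Y$ is at most $C(u_A+v_A)\Pr(A\text{ is bad})^{1/2}$. Using (\ref{eq:tails}) for the first two sums, and for the sets that are neither small nor large, we get
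\[
\Ex\,Y\leq\alpha\bigl((2+2C)e^{-2\theta^2N}+2C\,2^{-\theta N/2}\bigr)\leq\alpha e^{-2cN}
\]
for a suitable $c>0$ and all large~$N$. Markov's inequality completes the proof.
\end{proof}

\begin{lemma}\label{lem:hard}
$\BIS\APred\binTutte(1+q/\gamma,\,1+\gamma)$.
\end{lemma}

\begin{proof}
Let the input graph have $m$ vertices, and let $\calW$ be the list from Lemma~\ref{lem:subspaces}. Let $N=\lceil\lambda m/\epsilon\rceil$ for a large constant~$\lambda$. Choose an integer $k$ so that $\Gamma_0=q^{\kappa N-k}$ lies between $1/(q^2N)$ and $1/N$. Then $0\leq k-\kappa N=O(\log N)$. Every subspace in $\calW$ has dimension at most~$dm$, so the hypothesis of Lemma~\ref{lem:gadget} holds when $\lambda$ is large.

Replace each $W_i$ by $\ell_i$ copies of weight $\Gamma_0$, where $\ell_i=O(N)$ is an integer within $1$ of $\ln(1+\Gamma_i)/\ln(1+\Gamma_0)$. The weights $\Gamma_i$ take only two constant values, so this has the effect of changing each of them by a factor $1+O(1/N)$. The new list $\calW'$ has $\ell=O(N^2)$ members, and $Z(\calW')=e^{O(m/N)}Z(\calW)$.

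Now replace the members of $\calW'$, one at a time, by the $N$ random vectors of Lemma~\ref{lem:gadget}. Each replacement uses $k$ new coordinates, and each vector has weight~$\gamma$. Consider the replacement of~$W$. Fix a selection from the other members of the current list, and let $U$ be its span. Summing over whether $W$ is selected multiplies the term of this selection by $1+\Gamma_0q^{\dim U-\dim(U+W)}$, which is at least~$1$. After the replacement, the multiplier is the sum in Lemma~\ref{lem:gadget}. So the replacement multiplies $Z$ by $\alpha$, up to a relative error of $e^{-cN}$.

The final list is the set of columns of a binary matrix of polynomial size. With probability at least $1-\ell e^{-cN}$, its matroid $M$ satisfies
\[
Z(M)=\alpha^\ell\,e^{O(m/N)}Z(\calW).
\]
For large $\lambda$, the factor $e^{O(m/N)}$ lies within $e^{\pm\epsilon/3}$ and the failure probability is below~$1/20$. By (\ref{eq:Z}) and Lemma~\ref{lem:subspaces}, an estimate of $T(M;1+q/\gamma,1+\gamma)$ now yields an estimate of the number of independent sets. Choosing $k$ and the $\ell_i$, and estimating the normalising factors, requires $q$ and $\gamma$ only to inverse-polynomial accuracy.
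\end{proof}

\subsection{The proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For Item~(\ref{item:easy}), duality allows us to assume that $x\geq y$, so $x\geq1$. The case $y<1$ is Lemma~\ref{lem:strip}. The remaining cases follow from~\cite{ALOV}, after using (T1) to round irrational parameters down to rationals. If $y>1$ then $0<q\leq1$ and $\gamma>0$, and we use their FPRAS for $Z(M)$. If $y=1$ then $T(M;x,1)=\sum_kb_k(x-1)^{r-k}$, where $b_k$ counts the bases of the truncation to rank~$k$, and we use their FPRAS for bases.

For Item~(\ref{item:hard}), the conditions $q>1$ and $\max(x,y)\geq1$ force $x,y>1$. So Lemma~\ref{lem:hard} applies with $\gamma=y-1>0$.
\end{proof}

\section{Orientations and hyperplane arrangements}\label{sec:apps}

Several classical counting problems lie in the region covered by Item~(\ref{item:easy}).

\begin{corollary}\label{cor:apps}
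Each of the following quantities has an FPRAS.
\begin{enumerate}
\item The number of acyclic orientations of a graph.
\item The number of strongly connected orientations of a graph.
\item The number of regions of an arrangement of rational hyperplanes through the origin of~$\mathbb{R}^d$, where $d$ is part of the input.
\item The absolute value of any specified coefficient of the chromatic polynomial of a graph.
\end{enumerate}
\end{corollary}

\begin{proof}
We use theorems of Stanley, Las Vergnas, Zaslavsky and Whitney, all of which may be found in~\cite{BO,Bjorner}. Let $M$ be the cycle matroid of the graph. The first quantity is $T(M;2,0)$. The second is $T(M;0,2)$ if the graph is connected, and $0$ otherwise. The third is the value at $(2,0)$ of the Tutte polynomial of the matroid of normal vectors. Theorem~\ref{thm:main} applies in each case. Finally, a loopless graph with $v$ vertices has chromatic polynomial $\sum_k(-1)^k\omega_k\lambda^{v-k}$, so the fourth quantity is covered by Lemma~\ref{lem:count}.
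\end{proof}

\end{document}
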